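\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\gap}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}

\title{A Central Limit Theorem centered at the $L_p$ transportation cost in any dimension, with the sharp smoothness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study inference on the transportation cost $\W_p^p(P,Q)$, $p>1$, from two samples with $s$-H\"older densities on $[0,1]^d$, $d\ge2$. Let $q=\min(p,2)$ and $s_*=(d-2q)/\min(1,2q-2)$. For $s>s_*$ we construct a $\sqrt n$-consistent estimator which, once studentized, is asymptotically normal around $\W_p^p(P,Q)$ for every $P\ne Q$. The densities may vanish, the optimal map may be discontinuous and the optimal potentials need not be unique. For $s<s_*$ no estimator is $\sqrt n$-consistent at every such pair. More generally, the minimax risk is, up to logarithmic factors,
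$$n^{-1/2}+n^{-\frac{q(s+1)}{2s+d}}+n^{-\frac{s+q}{s+d}}.$$
The results yield a multivariate similarity test for fairness assessment.
\end{abstract}

\section{Introduction}

Let $P$ and $Q$ be probabilities on $\mathbb R^d$ and let $p>1$. The cost of transporting $P$ to $Q$ is
$$\W_p^p(P,Q)=\min_\pi\int|x-y|^p\,d\pi(x,y),$$
where $\pi$ runs over the couplings of $P$ and $Q$. We observe independent samples $X_1,\dots,X_n$ from $P$ and $Y_1,\dots,Y_m$ from $Q$, with empirical measures $P_n$ and $Q_m$. To build a confidence interval for the cost, or to certify that it lies below a tolerance, one needs a Central Limit Theorem (CLT) centered at $\W_p^p(P,Q)$.

On the real line, del Barrio, Gordaliza and Loubes \cite{BGL} proved a CLT for $\W_p^p(P_n,Q_m)$ around its expectation. Under smoothness conditions they replaced the expectation by $\W_p^p(P,Q)$, and derived a test of fairness for a real-valued score. They asked for sharper conditions for this change of centering, and proposed to apply the test directly to multivariate covariates.

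The CLT around the expectation holds in every dimension \cite{BL,BGSL}, but the centering is then a serious obstacle; see the survey \cite{survey}. Put $q=\min(p,2)$. For $d\ge5$ the bias of the empirical cost can be of order $n^{-q/d}$, and without smoothness no estimator improves on this by more than logarithmic factors \cite{MNW}; see also \cite{NWR,KW}. For absolutely continuous laws, limit theorems for the empirical cost with the natural centering are available for $d\le3$ \cite{HKMS,Kono}. In higher dimension the best result we know is due to Manole, Balakrishnan, Niles-Weed and Wasserman \cite{MBNW}. They obtain such a CLT for a smoothed estimator when $p=2$, the densities are bounded below and $s$-H\"older with $s>d/2-2$, and the optimal map is a smooth diffeomorphism. Regularity of the map is essential to their proof. It can fail for smooth densities when $p\neq 2$ or when the supports are not convex. To our knowledge, no CLT centered at $\W_p^p(P,Q)$ was available over a H\"older class of densities for $p\ne2$ and $d\ge4$.

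In this paper we determine how much smoothness is needed, for every $p>1$ and $d\ge2$, when nothing else is assumed about two densities on the unit cube. The threshold is
\begin{equation}\label{sstar}
s_*=\frac{d-2q}{\min(1,2q-2)}=
\begin{cases}
d-4,& p\ge2,\\
d-2p,& 3/2\le p\le2,\\
(d-2p)/(2p-2),& 1<p\le3/2.
\end{cases}
\end{equation}
Above it, a Gaussian limit centered at $\W_p^p(P,Q)$ holds at rate $\sqrt n$ for every $P\ne Q$. Below it, every estimator fails to be $\sqrt n$-consistent at some fixed pair $P\ne Q$. We also find the minimax rate, up to logarithmic factors, for all $s>0$. The main tool is a stability estimate for the dual problem which uses neither regularity of the optimal map nor a lower bound on the densities.

Section \ref{s:main} describes the estimator and states the CLT. Section \ref{s:opt} shows that the threshold is sharp and gives the minimax rates. Section \ref{s:fair} treats the similarity test and its use in Fair Learning. The main proofs are in the Appendix.

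\section{CLT for $L_p$ transportation cost in general dimension}\label{s:main}

Throughout, $\Omega=[0,1]^d$, $d\ge2$ and $c(x,y)=|x-y|^p$. For $s>0$, $\|f\|_s$ is the H\"older norm on $\Omega$. It controls the derivatives of order at most $\lceil s\rceil-1$ and the H\"older constants, with exponent $s-\lceil s\rceil+1$, of those of top order. We write $\F_s$ for the probabilities on $\Omega$ with a density of finite norm, $\F_s(M)$ for those with norm at most $M$, and $\F_s^+(M)$ for the members of $\F_s(M)$ with density at least $1/M$. The densities of $P$ and $Q$ are $f$ and $g$.

Let $\K$ be the set of pairs of continuous functions on $\Omega$ such that $\varphi(0)=0$ and
\begin{equation}\label{conj}
\varphi(x)=\min_{y\in\Omega}\,[c(x,y)-\psi(y)],\qquad \psi(y)=\min_{x\in\Omega}\,[c(x,y)-\varphi(x)].
\end{equation}
These functions are uniformly bounded and uniformly Lipschitz, and $\K$ is compact for the uniform norm. By Kantorovich duality \cite{Villani}, the gap
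$$\gap(\varphi,\psi;P,Q)=\W_p^p(P,Q)-\int\varphi\,dP-\int\psi\,dQ$$
is nonnegative on $\K$. It vanishes on a nonempty compact set $\K(P,Q)$, the set of optimal potentials.

We first estimate the densities. A set is semialgebraic of complexity at most $D$ if it is a Boolean combination of at most $D$ sets $\{H>0\}$, with $H$ a polynomial of degree at most $D$. The complexity of a map is that of its graph. Let $\mathcal A$ be the class of sets in $\mathbb R^d$ of complexity at most $D$, where $D=D(d,s)$ is fixed in the Appendix. This is a Vapnik--Chervonenkis (VC) class. We use the increasing concave function
$$\omega(x)=\sqrt{x\log(e/x)},\qquad 0\le x\le1,$$
and set
$$\Lambda_n(P')=\sup_{A\in\mathcal A}\frac{|P_n(A)-P'(A)|}{n^{-1/2}\omega(P'(A))+n^{-1}\log n}.$$
Let $\hat P_n$ minimize $\|f'\|_s+\Lambda_n(P')$ over the laws $P'\in\F_s$, where $f'$ denotes the density of $P'$. A minimizer exists by the Arzel\`a--Ascoli theorem, and all minimizers below are chosen measurably. This is a minimum distance estimator in the spirit of \cite{Yatracos}.

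We say that $P_0$ and $P_1$ are \emph{$(Z,N)$-close} if both belong to $\F_s(Z)$ and
\begin{equation}\label{close}
|P_1(A)-P_0(A)|\le\frac{Z}{\sqrt N}\,\omega\Big(\frac{P_0(A)+P_1(A)}2\Big),\qquad A\in\mathcal A.
\end{equation}

\begin{Lemma}\label{l:emp}
If $P\in\F_s(M)$ and $n\ge3$, then $P$ and $\hat P_n$ are $(Z,n)$-close for a random variable $Z\ge1$ such that $EZ^k\le C(k,d,s,M)$ for every $k$.
\end{Lemma}

\noindent\textbf{Proof.} We use the usual peeling argument. For $0\le j\le\lceil\log_2n\rceil$ put
$$V_j=\sup_{A\in\mathcal A,\ P(A)\le2^{-j}}|P_n(A)-P(A)|,\qquad v_j=\sqrt{\frac{(j+1)2^{-j}}n}+\frac{j+1}n.$$
The maximal inequality for VC classes and Talagrand's inequality \cite[Chapter 3]{GN} give
$$EV_j\le Cv_j,\qquad \Pr\big(V_j>2EV_j+C\sqrt{x2^{-j}/n}+Cx/n\big)\le e^{-x}.$$
Take $x=t(j+1)$ with $t\ge1$, sum over $j$, and use for each $A$ the largest admissible $j$. This yields $\Pr(\Lambda_n(P)>Ct)\le2e^{-t}$.

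Let $Z_0=M+\Lambda_n(P)$. Then $\hat P_n\in\F_s(Z_0)$ and $\Lambda_n(\hat P_n)\le Z_0$. With $x=(P(A)+\hat P_n(A))/2$, concavity of $\omega$ gives
$$|\hat P_n(A)-P(A)|\le2\min\big\{x,\ Z_0(n^{-1/2}\omega(x)+n^{-1}\log n)\big\}.$$
Finally, $\min(x,n^{-1}\log n)\le Cn^{-1/2}\omega(x)$, because this holds at $x=n^{-1}\log n$, $\omega$ increases and $\omega(x)/x$ decreases. So we can take $Z=CZ_0$. \hfill$\Box$

\medskip
Now split the samples into parts of sizes $n_1=\lfloor n/2\rfloor$, $n_2=n-n_1$ and $m_1=\lfloor m/2\rfloor$, $m_2=m-m_1$. From the first parts compute $\hat P_{n_1}$, $\hat Q_{m_1}$ and a pair $(\hat\varphi,\hat\psi)\in\K(\hat P_{n_1},\hat Q_{m_1})$. From the second parts compute
\begin{equation}\label{est}
\hat T_{n,m}=\frac1{n_2}\sum_{i>n_1}\hat\varphi(X_i)+\frac1{m_2}\sum_{j>m_1}\hat\psi(Y_j),\qquad
\hat\tau_{n,m}^2=\frac{\hat V_X}{n_2}+\frac{\hat V_Y}{m_2},
\end{equation}
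where $\hat V_X$ and $\hat V_Y$ are the empirical variances of the two groups of summands. Let $\bar T_{n,m}$ be the average of $\hat T_{n,m}$ and of the same estimator with the two parts exchanged. These statistics depend on $s$ but not on $M$. Our main result is the following.

\begin{Theorem}\label{t:clt}
Let $p>1$, let $P\ne Q$ belong to $\F_s$, and let $\frac n{n+m}\to\lambda\in(0,1)$. Assume that $s>s_*$. Then
\begin{itemize}
\item[(i)] $\hat\tau_{n,m}=O(n^{-1/2})$ and
$$\frac{\hat T_{n,m}-\W_p^p(P,Q)}{\hat\tau_{n,m}}\to_wN(0,1).$$
\item[(ii)] If, in addition, $\{x\in(0,1)^d:f(x)>0\}$ is connected, then for any $(\varphi,\psi)\in\K(P,Q)$,
$$\sqrt{\tfrac{nm}{n+m}}\big(\bar T_{n,m}-\W_p^p(P,Q)\big)\to_wN\big(0,(1-\lambda)\Var_P\varphi+\lambda\Var_Q\psi\big).$$
\end{itemize}
If $f$ and $g$ are positive on $\Omega$, the condition $s>s_*$ can be replaced by $s>(d-2q)/(2q-2)$.
\end{Theorem}

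Some comments follow. The variance in (ii) is that of the CLT around the expectation in \cite{BGL,BGSL}, so removing the bias costs nothing asymptotically. For $p=2$ it is the efficiency bound found in \cite{MBNW}. For positive densities and $p\ge2$ the condition reads $s>d/2-2$. This is the condition of \cite{MBNW}, now for every $p\ge2$ and with no hypothesis on the optimal map.

Part (i) allows disconnected supports. In that case the potentials need not be unique, and the empirical cost can have a non-Gaussian limit even in low dimension \cite{HKMS}. Splitting the sample restores normality because the second part only sees one pair of potentials. This device is known in other problems with non-unique optimizers \cite{LvdL}, and estimated Kantorovich potentials are evaluated on held-out data in \cite{JLS}. As in \cite{BGL}, the limits are for a fixed pair $(P,Q)$.

Given the first parts of the samples, the bias of $\hat T_{n,m}$ is exactly $-\gap(\hat\varphi,\hat\psi;P,Q)$. The whole difficulty is to prove that this gap is $o_P(n^{-1/2})$. For smooth, strongly convex Brenier potentials the gap is comparable to a squared $L_2$ distance between gradients \cite{HR}. Estimates without regularity of the map appear in \cite{Carlier,DM,MT}, the last two for sources that are bounded below on a convex set or log-concave. We use instead an elementary $L_1$ bound on the gradients, valid where the density is comparable to a constant. A smooth density can vanish on a complicated set, so we cut its level sets into pieces and apply the bound in suitable coordinates on each piece. The coordinates come from Yomdin's method \cite{Yomdin,Gromov} of combining Taylor approximation with parametrizations of semialgebraic sets.

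\section{Optimality and minimax rates}\label{s:opt}

For a class $\F$ of probabilities let
$$\mathcal R_{n,m}(\F)=\inf_T\sup_{P,Q\in\F}E\big|T-\W_p^p(P,Q)\big|,$$
the infimum being over all estimators. Define
\begin{equation}\label{rates}
r_1=\frac{q(s+1)}{2s+d},\qquad r_2=\frac{s+q}{s+d},\qquad r=\min(r_1,r_2).
\end{equation}
Then $r-\frac12$ has the sign of $s-s_*$. For $p\ge2$ we have $r=r_2$, since $d\ge2$.

\begin{Theorem}\label{t:minimax}
Let $p>1$, $s>0$ and $M\ge M_0(p,d,s)$. There is $C=C(p,d,s,M)$ such that the following holds for all large $n$ and all $m\ge n$.
\begin{itemize}
\item[(i)] If $r>1/2$, then $C^{-1}n^{-1/2}\le\mathcal R_{n,m}(\F_s(M))\le Cn^{-1/2}$.
\item[(ii)] If $r\le1/2$, then $n^{-r}(\log n)^{-C}\le\mathcal R_{n,m}(\F_s(M))\le Cn^{-r}(\log n)^4$.
\item[(iii)] For $\F_s^+(M)$ the upper bounds in (i) and (ii) hold with $r_1$ in place of $r$. If $p<2$, so do the lower bounds.
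\end{itemize}
All the upper bounds are attained by $\hat T_{n,m}$.
\end{Theorem}

As $s\to0$ we recover the exponent $q/d$ of \cite{MNW}, and as $p\to1$ the exponent $(s+1)/(2s+d)$ found by Liang \cite{Liang} for $\W_1$. The exponent $r_1$ comes from regions where the density is of order one. The exponent $r_2$ comes from regions where it is of order $n^{-s/(s+d)}$, so that it can break into bumps holding about one observation each. Niles-Weed and Berthet \cite{NWB} found a similar dichotomy for the different problem of estimating $P$ itself under $\W_p$ loss.

A minimax lower bound does not exclude a CLT at each fixed pair. The next result does, so it is a converse to Theorem \ref{t:clt}.

\begin{Theorem}\label{t:converse}
Let $p>1$ and $0<s<s_*$. For any sample sizes $m=m(n)$ and any estimators $T_n$ there are $P\ne Q$ in $\F_s$ such that $\sqrt n\,(T_n-\W_p^p(P,Q))$ is not bounded in probability.
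\end{Theorem}

We do not settle the borderline case $s=s_*$, the exact logarithmic factors, or the case of unbounded supports. We do not claim that (iii) is sharp for $p\ge2$, nor that $\hat P_n$ can be computed efficiently.

\section{Application to Fair Learning}\label{s:fair}

Let $X\in\Omega$ be a vector of covariates and $S\in\{0,1\}$ a protected attribute. Take $P=\mathcal L(X\mid S=0)$ and $Q=\mathcal L(X\mid S=1)$. Given a tolerance $\Delta_0>0$, the problem posed in \cite{BGL} is to test
$$H_0:\ \W_p(P,Q)\ge\Delta_0\qquad\text{against}\qquad H_1:\ \W_p(P,Q)<\Delta_0.$$
We reject $H_0$ when $\hat T_{n,m}+\hat\tau_{n,m}\Phi^{-1}(1-\alpha)<\Delta_0^p$, where $\Phi$ is the standard normal distribution function. Theorem \ref{t:clt} and the consistency given by Theorem \ref{t:minimax} have the following immediate consequence.

\begin{Corollary}
Let $P,Q\in\F_s$ with $s>s_*$, and let $\frac n{n+m}\to\lambda\in(0,1)$. The probability of rejection tends to $0$, $\alpha$ or $1$ according as $\W_p(P,Q)$ is larger than, equal to or smaller than $\Delta_0$. If $P\ne Q$, the interval $[\hat T_{n,m}\pm\hat\tau_{n,m}\Phi^{-1}(1-\alpha/2)]$ contains $\W_p^p(P,Q)$ with probability tending to $1-\alpha$.
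\end{Corollary}

An $L$-Lipschitz map multiplies $\W_p$ by at most $L$. Hence one rejection certifies, for all $L$-Lipschitz scores at once, that the laws of the score in the two groups are within distance $L\Delta_0$. This includes scores trained after the audit. With five continuous covariates and $p\ge2$, for instance, any smoothness $s>1$ is enough.

\section*{Appendix}
\setcounter{section}{1}\renewcommand{\thesection}{\Alph{section}}
\setcounter{equation}{0}\setcounter{Proposition}{0}

Constants $C$ may change from line to line. Unless stated otherwise they depend only on $p,d,s$, and $a\asymp b$ means $b/C\le a\le Cb$. We write $\Delta_z^2F(x)=F(x+z)+F(x-z)-2F(x)$. The partition of $\Omega$ into dyadic cubes of side $\ell=2^{-j}$ is $\mathcal D_j$, and $kI$ is the closed concentric dilate of a cube $I$. The upper bounds rest on the following deterministic estimate.

\begin{Proposition}\label{p:stab}
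Let $Z\ge1$ and $N\ge3$. Assume that $P_0,P_1$ are $(Z,N)$-close, and that so are $Q_0,Q_1$. Take any $(\varphi_i,\psi_i)\in\K(P_i,Q_i)$, $i=0,1$, and set
$$G=\gap(\varphi_1,\psi_1;P_0,Q_0)+\gap(\varphi_0,\psi_0;P_1,Q_1),\qquad
\varepsilon=\|\varphi_1-\varphi_0\|_\infty+\|\psi_1-\psi_0\|_\infty.$$
Then, for some $\eta=\eta(p,d,s)>0$,
$$G\le CZ^2\begin{cases}N^{-r}(\log N)^4,& r\le1/2,\\ N^{-1/2}(N^{-\eta}+\varepsilon^\eta),& r>1/2.\end{cases}$$
If $P_0$ and $Q_0$ have densities at least $1/M$, the same holds with $r_1$ in place of $r$ and $(MZ)^C$ in place of $Z^2$.
\end{Proposition}

We need two lemmas. Given $(\varphi,\psi)\in\K$, extend $\varphi$ to $\mathbb R^d$ by the first formula in (\ref{conj}). Let $Y(x)\subset\Omega$ be the set of minimizers in that formula and put $\partial\varphi(x)=\{\nabla_xc(x,y):y\in Y(x)\}$. On bounded sets $\varphi$ is Lipschitz and $\nabla_xc$ is $(q-1)$-H\"older. Hence, for $x,x'$ in a fixed bounded set,
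\begin{equation}\label{semi}
\varphi(x')\le\varphi(x)+\xi\cdot(x'-x)+C|x'-x|^q,\qquad\xi\in\partial\varphi(x).
\end{equation}
At points of differentiability $\partial\varphi(x)=\{\nabla\varphi(x)\}$. The first lemma says that $\partial\varphi$ oscillates little on an average cube.

\begin{Lemma}\label{l:osc}
For $j\ge0$ and $I\in\mathcal D_j$ there are $\xi_I\in\mathbb R^d$ and $\kappa_I\ge\ell^q$ such that $|\xi-\xi_I|\le\kappa_I/\ell$ for all $x\in3I$ and $\xi\in\partial\varphi(x)$, and
$$\sum_{I\in\mathcal D_j}\kappa_I\le C\ell^{q-d}.$$
\end{Lemma}

\noindent\textbf{Proof.} Let $|z|\le1$. By (\ref{semi}), $\Delta_z^2\varphi\le C|z|^q$ on $9\Omega$. If $\chi\ge0$ is a smooth cutoff supported in $9\Omega$ and equal to one on $7\Omega$, then $\int\chi\,\Delta_z^2\varphi=\int\varphi\,\Delta_z^2\chi=O(|z|^2)$. Therefore $\int_{7\Omega}|\Delta_z^2\varphi|\le C|z|^q$.

Let $\varphi_\ell=\varphi*k_\ell$, with $k_\ell$ an even mollifier at scale $\ell$. We have $\varphi_\ell-\varphi=\frac12\int\Delta_z^2\varphi\,k_\ell(z)\,dz$ and $D^2\varphi_\ell=\frac12\int\Delta_z^2\varphi\,D^2k_\ell(z)\,dz$. It follows that
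$$\int_{7\Omega}\big(|\varphi-\varphi_\ell|+\ell^2|D^2\varphi_\ell|\big)\le C\ell^q.$$
By Poincar\'e's inequality there are affine functions $L_I$ such that the numbers $o_I=\ell^{-d}\int_{7I}|\varphi-L_I|$ satisfy $\sum_Io_I\le C\ell^{q-d}$.

Consider the infimum of the affine functions $\varphi(x)+\xi\cdot(\,\cdot-x)$ over $x\in7I$ and $\xi\in\partial\varphi(x)$. It is concave and, by (\ref{semi}), lies within $C\ell^q$ of $\varphi$ on $7I$. A concave function $F$ on $7I$ satisfies $\sup_{5I}|F|\le C\ell^{-d}\int_{7I}|F|$ \cite[Section 6.3]{EG}. Thus $\sup_{5I}|\varphi-L_I|\le C(o_I+\ell^q)$. Using (\ref{semi}) with $x\in3I$ and $|x'-x|=\ell$, we get $\ell|\xi-\nabla L_I|\le C(o_I+\ell^q)$. Take $\xi_I=\nabla L_I$ and $\kappa_I=C(o_I+\ell^q)$. \hfill$\Box$

\medskip
The second lemma provides charts with almost constant Jacobian. We use the Yomdin--Gromov lemma \cite{Yomdin,Gromov}; complete proofs are in \cite{Burguet,BN}. It states that a semialgebraic set $X\subset[-1,1]^l$ of dimension at most $k$ is the union of the images of at most $C$ semialgebraic maps $(0,1)^k\to X$, each with complexity and $C^\nu$ norm at most $C$. Here $C$ depends only on $l$, $\nu$ and the complexity of $X$. We also use that images, derivatives, semialgebraic choice and cylindrical decomposition preserve bounds on complexity \cite{vdD}.

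\begin{Lemma}\label{l:charts}
Let $\nu\geq 1$ and let $X\subset[0,1]^k$, $F:X\to[-1,1]^2$ and $W:X\to(0,1]$ be semialgebraic. There are at most countably many injective semialgebraic maps $\gamma:(0,1)^k\to X$ of complexity at most $C$, whose images are disjoint and cover almost all of $X$, and numbers $v_\gamma>0$, such that
$$\|\gamma\|_{C^\nu}+\|F\circ\gamma\|_{C^\nu}\le C,\qquad(W\circ\gamma)\,|\det D\gamma|\asymp v_\gamma,\qquad\sum_\gamma v_\gamma^{1/4}\le C.$$
The constants depend only on $k$, $\nu$ and the complexities of $X,F,W$.
\end{Lemma}

\noindent\textbf{Proof.} We use induction on $k$, the case $k=0$ being trivial. The Yomdin--Gromov lemma, applied to the graph of $F$, gives boundedly many maps $\sigma_i:(0,1)^k\to X$ covering $X$, with $\sigma_i$ and $F\circ\sigma_i$ bounded in $C^\nu$. By semialgebraic choice there are sets $E_i$ of bounded complexity such that $\sigma_i$ is injective on $E_i$ and the sets $\sigma_i(E_i)$ partition $X$. Critical points of $\sigma_i$ have a null image. The rest of $E_i$ is the disjoint union, over integers $l\ge-C$, of
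$$E_{i,l}=\big\{t\in E_i:\ 2^{-l-1}<W(\sigma_i(t))\,|\det D\sigma_i(t)|\le2^{-l}\big\}.$$
The complexity of $E_{i,l}$ is bounded independently of $l$. Up to a null set, it is thus a disjoint union of boundedly many bands
$$\{(t',t_k):\ t'\in X',\ a(t')<t_k<b(t')\},$$
where $X'$ and $0\le a<b\le1$ have bounded complexity. Apply the induction hypothesis to $X'$, the map $(a,b)$ and the weight $b-a$. For each resulting chart $\gamma'$ put
$$\gamma(t',t_k)=\sigma_i\big(\gamma'(t'),\ (1-t_k)\,a(\gamma'(t'))+t_k\,b(\gamma'(t'))\big),\qquad v_\gamma=2^{-l}v_{\gamma'}.$$
The inner map is injective and bounded in $C^\nu$, and its Jacobian is $((b-a)\circ\gamma')\,|\det D\gamma'|\asymp v_{\gamma'}$. All the assertions follow, the last one because $\sum_l2^{-l/4}\le C$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Proposition \ref{p:stab}.}

\emph{Step 1: the local gap.} Let $f_i$ be the density of $P_i$ and $w=\varphi_1-\varphi_0$. By optimality of both pairs,
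\begin{equation}\label{Gid}
G=\int w\,d(P_1-P_0)+\int(\psi_1-\psi_0)\,d(Q_1-Q_0).
\end{equation}
We bound the first integral; the second is treated in the same way. Let $Y_i(x)$ be the set $Y(x)$ associated with $(\varphi_i,\psi_i)$. For $x\in\Omega$ put
$$\zeta_0(x)=\min_{y\in Y_0(x)}\,[c(x,y)-\varphi_1(x)-\psi_1(y)]\ge0.$$
If $y$ attains this minimum, then
\begin{equation}\label{loc}
\varphi_1(x')-\varphi_1(x)\le c(x',y)-c(x,y)+\zeta_0(x),\qquad x'\in\mathbb R^d.
\end{equation}
Define $\zeta_1$ by exchanging the indices, and let $\zeta=\min(\zeta_0,\zeta_1)$. An optimal coupling $\pi_0$ of $P_0$ and $Q_0$ is concentrated on $\{y\in Y_0(x)\}$, and $\gap(\varphi_1,\psi_1;P_0,Q_0)=\int(c-\varphi_1-\psi_1)\,d\pi_0$. Together with the symmetric statement, this gives
\begin{equation}\label{zetaG}
\int\zeta\,(f_0+f_1)\le G.
\end{equation}

Set $h=(f_0+f_1)/2Z$ and $u=(f_1-f_0)/2Z$. Then $\|h\|_s\le1$, $\|u\|_s\le1$ and $|u|\le h$. We have $\omega(x)\le\sqrt K\omega(y)$ whenever $x\le Ky$ and $K\ge1$, so (\ref{close}) implies
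\begin{equation}\label{disc}
\Big|\int_Au\Big|\le\sqrt{Z/N}\ \omega\Big(\int_Ah\Big),\qquad A\in\mathcal A.
\end{equation}
All the sets $A$ used below have complexity bounded in terms of $d$ and $s$. We choose $D(d,s)$ so that they belong to $\mathcal A$, together with their intersections with half-spaces. Integrating over level sets, we obtain for such $A$ and any affine function $a$
\begin{equation}\label{aff}
\Big|\int_Aa\,u\Big|\le2\sup_A|a|\ \sqrt{Z/N}\ \omega\Big(\int_Ah\Big).
\end{equation}

\emph{Step 2: decomposition by the size of the density.} Let $J$ be the largest integer with $2^{J(s+d)}\le N$. For $I\in\mathcal D_j$ let $H_I$ and $U_I$ be the Taylor polynomials of $h$ and $u$ of degree $\lceil s\rceil-1$ at the center of $I$. They approximate $h$ and $u$ within $C_0\ell^s$ on $I$. Fix $K_0$ with $K_0-2C_0\ge2^{-s}K_0$ and define $A_{-1}=\emptyset$, $A_J=\Omega$ and
$$A_j=\bigcup_{I\in\mathcal D_j}\{x\in I:\ H_I(x)>K_02^{-js}\},\qquad0\le j<J.$$
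By the choice of $K_0$ these sets increase with $j$. For $I\in\mathcal D_j$, $j\le J$, put $R_I=I\setminus A_{j-1}$ and $S_I=R_I\cap A_j$. Each of them is cut out of $I$ by at most two polynomial inequalities, and
\begin{equation}\label{levels}
h\le C\ell^s\ \text{ on }R_I,\qquad h\asymp\ell^s\ \text{ on }S_I\ \text{ if }j<J.
\end{equation}

Lemma \ref{l:osc}, applied to $\varphi_0$ and $\varphi_1$, gives vectors $\xi_{0,I},\xi_{1,I}$ and two numbers, whose sum we call $\kappa_I$. The function $\varphi_i(x)-\xi_{i,I}\cdot x$ is $\kappa_I/\ell$-Lipschitz on $3I$. Hence a best uniform affine approximation $a_I$ of $w$ on $I$ satisfies
\begin{equation}\label{best}
\sup_I|w-a_I|\le C(\kappa_I\wedge\varepsilon).
\end{equation}
Let $I'$ be the parent of $I$, with $a_{\Omega'}=0$. The sets $S_I$ partition $\Omega$, and a point of $S_I$ lies in $R_{\tilde I}$ exactly when $\tilde I\supset I$. Telescoping along these cubes,
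\begin{equation}\label{tele}
\int wu=\sum_{j=0}^J\sum_{I\in\mathcal D_j}\Big[\int_{R_I}(a_I-a_{I'})\,u+\int_{S_I}(w-a_I)\,u\Big].
\end{equation}

Fix $0<b\le\min(r_1,3/4)$. We claim that
\begin{equation}\label{claim}
\Big|\int_{S_I}(w-a_I)u\Big|\le\frac14\int_{S_I}\zeta h
+CZ\Big[\kappa_I\,\frac{(\log N)^3}{N^b}\,\ell^{(s+d)(1-b)}+(\kappa_I\wedge\varepsilon)\,\frac{\omega(\ell^{s+d})}{\sqrt N}\Big].
\end{equation}
Write $\kappa=\kappa_I$ and $\xi_i=\xi_{i,I}$. The left side is at most $C\kappa\int_{S_I}h$. This proves the claim for $j=J$, since then $\ell^{s+d}\le C/N$.

The same bound proves the claim when $\ell|\xi_1-\xi_0|\ge K_1\kappa$, with $K_1$ a large constant. Indeed, take $x\in I$ and apply (\ref{loc}) with $x'=x+\ell(\xi_1-\xi_0)/|\xi_1-\xi_0|$. This gives
$$\zeta_0(x)\ge\ell|\xi_1-\xi_0|-2\kappa-C\ell^q\ge(K_1-C)\kappa,$$
and the same holds for $\zeta_1$.

In Steps 3 to 5 we may therefore assume that $j<J$ and $\ell|\xi_1-\xi_0|<K_1\kappa$. Then the oscillation of $w$ on $I$ is at most $C(\kappa\wedge\varepsilon)$.

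\emph{Step 3: charts.} On $S_I$ we have $|U_I|\le h+C_0\ell^s\le C\ell^s$. Rescale $I$ to the unit cube and apply Lemma \ref{l:charts} to $S_I$, with $\nu=\lceil s\rceil+1$, $W=1$ and $F=(U_I/C\ell^s,0)$. Scaling back, we obtain charts $\gamma$ whose images $S$ partition $S_I$ up to a null set. Their derivatives of orders $1$ to $\nu$ are bounded by $C\ell$, and $|\det D\gamma|\asymp\ell^dv_\gamma$. Moreover,
\begin{equation}\label{rho}
\rho=\ell^{-s}\,u\circ\gamma\quad\text{satisfies}\quad\|\rho\|_s\le C.
\end{equation}
For the part $\ell^{-s}U_I\circ\gamma$ this is given by the lemma. For the remainder it holds because $\ell^{-s}(u-U_I)$, rescaled to the unit cube, has bounded H\"older norm.

The masses $\mu_S=\int_Sh$ satisfy $\mu_S\asymp\ell^{s+d}v_\gamma$. Since $\omega(xy)\le\omega(x)\omega(y)$ and $\omega(x)\le Cx^{1/4}$,
\begin{equation}\label{sums}
\sum_S\mu_S^{1-b}\le C\ell^{(s+d)(1-b)},\qquad\sum_S\omega(\mu_S)\le C\omega(\ell^{s+d}).
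\end{equation}
Let $\tilde w=w\circ\gamma$ and let $\bar w_S$ be its mean over $(0,1)^d$. The affine function $\bar w_S-a_I$ is bounded by $C(\kappa\wedge\varepsilon)$ on $S$. By (\ref{aff}) and (\ref{sums}), the claim will follow once we prove, for each chart,
\begin{equation}\label{chart}
\Big|\int_S(w-\bar w_S)\,u\Big|\le\frac14\int_S\zeta h+CZ\kappa(\log N)^3N^{-b}\mu_S^{1-b}.
\end{equation}

\emph{Step 4: the gap controls the gradient.} We show that, for all $\tau>0$,
\begin{equation}\label{grad}
\int_{(0,1)^d}|\nabla\tilde w|\le\frac C\tau\int_{(0,1)^d}\zeta\circ\gamma+C\kappa\tau^{q-1}.
\end{equation}
The functions $\tilde\varphi_i=\varphi_i\circ\gamma-\xi_0\cdot\gamma$ are $C\kappa$-Lipschitz and $\tilde w=\tilde\varphi_1-\tilde\varphi_0$. So we may assume $\tau<1/2$.

Let $t\in(\tau,1-\tau)^d$ be a point where both $\tilde\varphi_i$ are differentiable. For $y\in Y_i(\gamma(t))$ consider $c_y=c(\gamma(\cdot),y)-\xi_0\cdot\gamma$. Its gradient is $D\gamma^\top(\nabla_xc(\gamma,y)-\xi_0)$, and $|\nabla_xc(\gamma(t),y)-\xi_0|\le C\kappa/\ell$. Therefore
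$$|\nabla c_y(t')-\nabla c_y(t)|\le C\ell^q|t'-t|^{q-1}+C\kappa|t'-t|\le C\kappa|t'-t|^{q-1}.$$
Also $c_y-\tilde\varphi_i$ is minimal at $t$, so $\nabla c_y(t)=\nabla\tilde\varphi_i(t)$.

Let $z=\pm\tau\mathbf e_k$, with $\mathbf e_k$ a coordinate vector. Using first (\ref{loc}) and then a point of $Y_1(\gamma(t))$, we get
\begin{align*}
\tilde\varphi_1(t+z)-\tilde\varphi_1(t)&\le\nabla\tilde\varphi_0(t)\cdot z+C_1\kappa\tau^q+\zeta_0(\gamma(t)),\\
\tilde\varphi_1(t-z)-\tilde\varphi_1(t)&\le-\nabla\tilde\varphi_1(t)\cdot z+C_1\kappa\tau^q.
\end{align*}
Put $\beta_i=2C_1\kappa\tau^q-\Delta_z^2\tilde\varphi_i$. The second inequality, used with both signs of $z$, gives $\beta_1\ge0$. The sum of the two gives $\tau|\partial_k\tilde w|\le\zeta_0\circ\gamma+\beta_1$. The same holds with the indices exchanged. Hence
$$\tau|\partial_k\tilde w|\le\zeta\circ\gamma+\beta_0+\beta_1\qquad\text{a.e. on }(\tau,1-\tau)^d.$$
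For an $L$-Lipschitz function $F$ on $(0,1)$, cancellation gives $|\int_\tau^{1-\tau}\Delta_\tau^2F|\le2L\tau^2$. Thus the integral of $\beta_i$ over $(\tau,1-\tau)^d$ is at most $C\kappa\tau^q$. The remaining boundary layer contributes at most $C\kappa\tau$ to $\int|\nabla\tilde w|$. This proves (\ref{grad}).

\emph{Step 5: proof of (\ref{chart}).} Write $\mu=\mu_S$ and $\theta=\log N/(N\mu)$. If $\theta\ge1$, the left side of (\ref{chart}) is at most $C\kappa\mu\le C\kappa\mu\theta^b$, which is enough. Assume $\theta<1$, and let $k_0\le C\log N$ be the largest integer with $2^{-k_0(2s+d)}\ge\theta$.

Put $\tilde u=\mu^{-1}(u\circ\gamma)|\det D\gamma|$. This is $\rho$ times a continuous function $\asymp1$. Let $E_k$ denote averaging over the dyadic cubes $B$ of side $2^{-k}$ in $(0,1)^d$. For $k\le k_0$ we have $\int_{\gamma(B)}h\asymp\mu2^{-kd}\ge1/N$. So (\ref{disc}), applied to $\gamma(B)$, gives
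\begin{equation}\label{avg}
\|E_k\tilde u\|_\infty\le C\sqrt{Z\theta\,2^{kd}},\qquad k\le k_0.
\end{equation}
In particular, each dyadic cube of side $2^{-k_0}$ contains a point where $|\rho|\le C\sqrt Z\,2^{-k_0s}$. We deduce that
\begin{equation}\label{sup}
\|\tilde u\|_\infty\le C\|\rho\|_\infty\le C\sqrt Z\,2^{-k_0s}.
\end{equation}
To see this, take a cube of side $K2^{-k_0}$, and let $V$ be the supremum on it of the modulus of the Taylor polynomial of $\rho$. That polynomial varies by at most $CV/K$ on each subcube of side $2^{-k_0}$. By (\ref{rho}), $V\le C(\sqrt Z+K^s)2^{-k_0s}+CV/K$, and (\ref{sup}) follows for a large constant $K$. If $K2^{-k_0}>1$, it follows directly from (\ref{rho}).

Since $d\ge2$, (\ref{avg}) and (\ref{sup}) give
$$\delta:=\sum_{k\ge1}2^{-k}\|E_k\tilde u\|_\infty\le C\sqrt Z\,(k_0+1)\,2^{-k_0(s+1)},\qquad\text{hence}\qquad\delta^q\le CZ(\log N)^2\theta^{r_1}.$$
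By Poincar\'e's inequality, $\|E_k\tilde w-E_{k-1}\tilde w\|_{L_1}\le C2^{-k}\int|\nabla\tilde w|$. Consequently
$$\Big|\int_S(w-\bar w_S)u\Big|=\mu\,\Big|\sum_{k\ge1}\int(E_k\tilde w-E_{k-1}\tilde w)\,E_k\tilde u\Big|\le C\mu\delta\int|\nabla\tilde w|.$$
Note that $\mu\int\zeta\circ\gamma\asymp\int_S\zeta h$. Using (\ref{grad}) with $\tau$ a large constant multiple of $\delta$, we bound the last expression by $\frac14\int_S\zeta h+C\kappa\mu\delta^q$. As $\theta^{r_1}\le\theta^b$, this proves (\ref{chart}) and hence (\ref{claim}).

\emph{Step 6: summation.} In (\ref{tele}) we bound the integrals over $S_I$ by (\ref{claim}). We bound those over $R_I$ by (\ref{aff}), (\ref{levels}) and (\ref{best}), using $|a_\Omega|\le2\varepsilon\le C$ at the root. Lemma \ref{l:osc} gives $\sum_{I\in\mathcal D_j}\kappa_I\wedge\varepsilon\le C2^{jd}(2^{-jq}\wedge\varepsilon)$. Multiplying by $2Z$ and using (\ref{zetaG}), we find $\int w\,d(P_1-P_0)\le G/4+CZ^2\Sigma$, where
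$$\Sigma=\sum_{j=0}^J\Big[\frac{(\log N)^3}{N^b}\,2^{j(s+d)(b-r_2)}+\sqrt{\frac{j+1}N}\ 2^{j(d-s)/2}\,(2^{-jq}\wedge\varepsilon)\Big].$$
The second integral in (\ref{Gid}) obeys the same bound, so $G\le CZ^2\Sigma$.

Take $b=\min(r,3/4)$. The first terms of $\Sigma$ add up to at most $CN^{-b}(\log N)^4$. If $r\le1/2$, then $2^{j(s+d)}\le N$ gives
$$N^{-1/2}2^{j(d-s)/2-jq}=2^{-j(s+q)}\big(2^{j(s+d)}/N\big)^{1/2}\le2^{-j(s+q)}\big(2^{j(s+d)}/N\big)^r\le N^{-r},$$
and the first bound follows. If $r>1/2$, then $(d-s)/2<q$. We use $2^{-jq}\wedge\varepsilon\le2^{-jq(1-\eta)}\varepsilon^\eta$ with $\eta$ small, and the second bound follows.

Finally, suppose that $f_0\ge1/M$. By (\ref{levels}), $R_I$ and $S_I$ are empty unless $2^{js}\le CMZ$, and likewise on the side of $Q_0$. Only these levels contribute to $\Sigma$, and on them $2^j\le C(MZ)^{1/s}$. The choice $b=\min(r_1,3/4)$ gives the last assertion. \hfill$\Box$

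\medskip
\noindent\textbf{Proof of Theorem \ref{t:clt} and of the upper bounds in Theorem \ref{t:minimax}.} Let $P^{(2)},Q^{(2)}$ be the empirical measures of the second parts of the samples, and let $\hat\gap=\gap(\hat\varphi,\hat\psi;P,Q)$. Then
\begin{equation}\label{dec}
\hat T_{n,m}-\W_p^p(P,Q)=\int\hat\varphi\,d(P^{(2)}-P)+\int\hat\psi\,d(Q^{(2)}-Q)-\hat\gap.
\end{equation}
Given the first parts, the two integrals are independent averages of centered i.i.d. variables bounded by $C$. We bound $\hat\gap\le G$ by Lemma \ref{l:emp} and Proposition \ref{p:stab}, with $N=\min(n_1,m_1)$ and $\varepsilon\le C$. Taking expectations proves all the upper bounds in Theorem \ref{t:minimax}.

Under the hypotheses of Theorem \ref{t:clt} we have $r>1/2$, or else the densities are positive and $r_1>1/2$. In particular $\hat\gap\to0$ in probability. The gap is continuous on the compact set $\K$ and vanishes only on $\K(P,Q)$. Hence the uniform distance $\hat\varepsilon$ from $(\hat\varphi,\hat\psi)$ to $\K(P,Q)$ tends to zero in probability. We apply Proposition \ref{p:stab} again, now taking for $(\varphi_0,\psi_0)$ a nearest point of $\K(P,Q)$. This gives $\sqrt n\,\hat\gap\to0$ in probability.

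Fix an optimal coupling $\pi$ of $P$ and $Q$. Every $(\varphi,\psi)\in\K(P,Q)$ satisfies
\begin{equation}\label{foc}
\varphi(x)+\psi(y)=c(x,y),\qquad\nabla\varphi(x)=\nabla_xc(x,y)\qquad\pi\text{-a.s.}
\end{equation}
If $\Var_P\varphi=0$, then $\varphi$ is constant on the open set $O=\{x\in(0,1)^d:f(x)>0\}$. By (\ref{foc}) this forces $x=y$ $\pi$-a.s., that is, $P=Q$. By compactness, $\Var_P\varphi$ is therefore bounded away from zero on $\K(P,Q)$. The same is true of $\Var_P\hat\varphi$ with probability tending to one. Conditionally on the first parts, the Berry--Esseen theorem applies to the integrals in (\ref{dec}), and Chebyshev's inequality shows that $\hat V_X-\Var_P\hat\varphi$ and $\hat V_Y-\Var_Q\hat\psi$ vanish in probability. This proves (i).

If $O$ is connected, (\ref{foc}) determines $\varphi$ $P$-a.s., and then $\psi$ $Q$-a.s., up to additive constants. So $\Var_P(\hat\varphi-\varphi)+\Var_Q(\hat\psi-\psi)\le\hat\varepsilon^2$ for any fixed optimal pair. We may thus replace $(\hat\varphi,\hat\psi)$ by $(\varphi,\psi)$ in the integrals of (\ref{dec}), with an error $o_P(n^{-1/2})$. Averaging over the two splits,
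$$\bar T_{n,m}-\W_p^p(P,Q)=\int\varphi\,d(P_n-P)+\int\psi\,d(Q_m-Q)+o_P(n^{-1/2}),$$
and (ii) follows. \hfill$\Box$

\medskip
The lower bounds use two families of densities on which the cost is exactly additive.

\begin{Lemma}\label{l:fam}
Let $B_z=B(x_z,\ell_z)$ be at most countably many disjoint balls in $(0,1/4)^d$. There are a law $Q$, a density $f_*$ and functions $b_z$, supported in $B_z$ and with zero integral, with the following properties. For all $t=(t_z)$ with $|t_z|\le1$, $f_*+\sum_zt_zb_z$ is the density of a law $P_t$. The laws $P_t$ and $Q$ belong to $\F_s(M_0)$, and
$$\W_p^p(P_t,Q)=\W_p^p(P_0,Q)+\sum_z\Psi_{\ell_z}(t_z)$$
for some continuous convex functions $\Psi_\ell$. The construction can be made to satisfy either of the following:
\begin{itemize}
\item[(a)] $P_t,Q\in\F_s^+(M_0)$, $\ \int b_z^2/f_*\le\ell_z^{2s+d}$ and $\Psi_\ell(t)\asymp\ell^{d+p(s+1)}|t|^p$;
\item[(b)] $\int b_z^2/f_*\le\ell_z^{s+d}$ and $\Psi_\ell(t)\asymp\ell^{d+s+q}|t|$.
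\end{itemize}
\end{Lemma}

\noindent\textbf{Proof.} For a smooth function $a$ compactly supported in the open unit ball, write $a^z(x)=\ell_z^sa((x-x_z)/\ell_z)$. Sums of the $a^z$ with bounded coefficients have bounded H\"older norm.

(a) Let $b\ne0$ be smooth, radial, supported in $\{1/4\le|x|\le1/2\}$, with zero integral and $|b|\le1/2$. Take $f_*=g=1$ and $b_z=b^z$. On the unit ball, the monotone radial map from $1+tb$ to $1$ sends the radius $\varrho$ to $(\varrho^d+t\bar b(\varrho))^{1/d}$, where $\bar b(\varrho)=d\int_0^\varrho b(x)x^{d-1}dx$. Its cost is $\asymp|t|^p$. Let $\Psi_{\ell_z}(t_z)$ be the cost of the corresponding map in $B_z$. It has the stated order by scaling.

It remains to see that these maps, extended by the identity, are optimal. Let $\vartheta_z(x)=(\ell_z-|x-x_z|)_+$. Then $\Psi_{\ell_z}(t_z)$ is the optimal one-dimensional cost between the images under $\vartheta_z$ of $P_t$ and $Q$ restricted to $B_z$. In particular it is convex in $t_z$. The point $(0,0)$ is in the support of the monotone coupling, so this problem has optimal potentials with $\varphi_z(0)=\psi_z(0)=0$. They satisfy $\varphi_z(x)\le x^p$ and $\psi_z(y)\le y^p$.

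Put $\varphi=\sum\varphi_z\circ\vartheta_z$, $\psi=\sum\psi_z\circ\vartheta_z$ and $\vartheta=\sum\vartheta_z$. If $x$ and $y$ lie in the same ball, $\varphi(x)+\psi(y)\le|\vartheta(x)-\vartheta(y)|^p\le|x-y|^p$. Otherwise $\varphi(x)+\psi(y)\le\vartheta(x)^p+\vartheta(y)^p\le|x-y|^p$. So the pair is feasible, and its dual value is $\sum_z\Psi_{\ell_z}(t_z)$.

(b) Let $\varrho>0$ be a small constant. Let $a\ge0$ be a small nonzero smooth function supported in $B(0,\varrho/2)$, and put $a_\pm=a(\cdot\mp\varrho\mathbf e_2)$. Call $B(x_z,2\varrho\ell_z)$ the core of $B_z$. Take $b_z=a_+^z-a_-^z$ and $f_*=f_\circ+\sum_z(a_+^z+a_-^z)$. Here $f_\circ$ is a multiple of a fixed smooth bump which carries the remaining mass, supported in the core of one more ball in $(1/4,1/2)^d$. Let $Q$ be the translate of $P_0$ by $v$, where $v=0$ if $p\le2$ and $v=\mathbf e_1/2$ if $p>2$.

Define $\tilde c(x)=|x|^p$ if $p\le2$, and $\tilde c(x)=|v+x|^p-|v|^p-p|v|^{p-2}v\cdot x$ if $p>2$. In both cases $\tilde c(x)\asymp|x|^q$ on bounded sets. The mean of $P_t$ in the direction $\mathbf e_1$ does not depend on $t$. Therefore $\W_p^p(P_t,Q)-|v|^p$ is the optimal cost from $P_t$ to $P_0$ for the cost function $\tilde c(y-x)$.

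If $\varrho$ is small, any move from a given core to another core costs more than any move inside the given core. Each core has the same mass under $P_t$ and $P_0$. So in any coupling the mass leaving a core can be redirected to replace the mass entering it, without raising the cost. The cost is thus the sum of the costs inside the cores. In the core of $B_z$, a mass $|t_z|\int a_+^z\asymp|t_z|\ell_z^{s+d}$ must move a distance $\asymp\ell_z$, and nothing else needs to move. Finally, $\int b_z^2/f_*=2\ell_z^{s+d}\int a\le\ell_z^{s+d}$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of the lower bounds in Theorem \ref{t:minimax}.} In Lemma \ref{l:fam} the law $Q$ does not depend on $t$, so the second sample carries no information about $t$.

First use (a) with a single fixed ball. By convexity, the values of $\Psi_\ell$ at $1/2$ and $1/2+n^{-1/2}$ differ by at least $2\Psi_\ell(1/2)n^{-1/2}$. The $\chi^2$ divergence between the two densities is $O(1/n)$. Le Cam's two-point method gives the lower bound $n^{-1/2}/C$.

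For the other bounds we use moment matching, as in \cite{LNS}. Use (a) with $\ell=n^{-1/(2s+d)}$ and $\beta=p$, assuming $p<2$, or use (b) with $\ell=n^{-1/(s+d)}$ and $\beta=1$. Fix a cube $V\subset(0,1/4)^d$ and place in it $L\asymp|V|\ell^{-d}$ disjoint balls of radius $\ell$. There may be other balls outside $V$, whose parameters we keep fixed. We have $\Psi_\ell(t)\asymp\Gamma|t|^\beta$ with $\beta<2$, where $\ell^{-d}\Gamma$ equals $n^{-r_1}$ in case (a) and $n^{-r_2}$ in case (b).

Let $k=\lceil\log n\rceil$, and let $\Gamma\epsilon_k$ be the uniform distance on $[-1,1]$ from $\Psi_\ell$ to the polynomials of degree at most $k$. By Markov's inequality, the second derivative of the best approximation is at most $Ck^4\Gamma$. Taking second differences at $0$ gives $t^\beta\le C(\epsilon_k+k^4t^2)$ for $0<t<1$. Since $\beta<2$, this implies $\epsilon_k\ge k^{-4\beta/(2-\beta)}/C$.

By the Hahn--Banach theorem there are two probabilities on $[-1,1]$ with equal moments up to order $k$, under which the means of $\Psi_\ell$ differ by $2\Gamma\epsilon_k$. Let $\nu_+$ and $\nu_-$ be their equal-weight mixtures with $\delta_0$. Draw the $L$ parameters independently from $\nu_+$, or independently from $\nu_-$. The means of $\W_p^p(P_t,Q)$ under the two priors differ by $L\Gamma\epsilon_k$. Its standard deviations are $O(\Gamma\sqrt L)=o(L\Gamma\epsilon_k)$.

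We now compare the two resulting laws of $(X_1,\dots,X_n)$. The masses $p_z=P_t(B_z)$ do not depend on $t$, so we may condition on which observations fall in which ball. The balls then become independent. Suppose that $n_z$ observations fall in $B_z$. Their likelihood relative to $P_0(\cdot\mid B_z)^{\otimes n_z}$ is
$$\mathcal L_\pm=\int\prod_{X_i\in B_z}\Big(1+t\,\frac{b_z(X_i)}{f_*(X_i)}\Big)\,d\nu_\pm(t)\ge\frac12.$$
Expand the product into orthogonal terms. The Kullback--Leibler divergence within the ball is at most
$$2E_0(\mathcal L_+-\mathcal L_-)^2\le2\sum_{j>k}\binom{n_z}j\Big(\frac1{p_z}\int\frac{b_z^2}{f_*}\Big)^j.$$
We have $E\binom{n_z}j=\binom njp_z^j$ and $\int b_z^2/f_*\le1/n$. So the total divergence is at most $2L\sum_{j>k}1/j!$, which tends to zero.

No test can therefore separate the two priors asymptotically. It follows that, for $n\ge n_0(V)$ and under their equal-weight mixture, every estimator $T$ satisfies
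\begin{equation}\label{lower}
\Pr\big(|T-\W_p^p(P_t,Q)|\ge L\Gamma\epsilon_k/4\big)\ge1/3.
\end{equation}
For large $n$, $L\Gamma\epsilon_k$ is at least $n^{-r_1}(\log n)^{-C}$ in case (a) and $n^{-r_2}(\log n)^{-C}$ in case (b). Since $r=r_2$ when $p\ge2$, all the lower bounds follow. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{t:converse}.} Here $r<1/2$. We use the construction above whose exponent is $r$. Take disjoint cubes $V_0,V_1,\dots$ in $(0,1/4)^d$. In $V_0$ put one ball with parameter $1$, which ensures $P_t\ne Q$. For $i\ge1$ choose increasing sample sizes $n_i\ge n_0(V_i)$ so large that the threshold in (\ref{lower}) for the cube $V_i$ exceeds $i\,n_i^{-1/2}$.

Apply Lemma \ref{l:fam} to all the corresponding balls at once, and draw the parameters in different cubes independently from their mixture priors. Let
$$\pi_i(t)=\Pr\nolimits_{P_t,Q}\big(\sqrt{n_i}\,|T_{n_i}-\W_p^p(P_t,Q)|\ge i\big).$$
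The bound (\ref{lower}) holds conditionally on the parameters outside $V_i$, so $E\pi_i(t)\ge1/3$ for every $i$. By Fatou's lemma, $E\limsup_i\pi_i(t)\ge1/3$. Hence there is a fixed $t$ with $\limsup_i\pi_i(t)\ge1/3$, and the pair $(P_t,Q)$ has the required property. \hfill$\Box$

\begin{thebibliography}{99}\small

\bibitem{BN} G. Binyamini and D. Novikov. Complex cellular structures. \emph{Ann. of Math.}, 190, 2019.

\bibitem{Burguet} D. Burguet. A proof of Yomdin--Gromov's algebraic lemma. \emph{Israel J. Math.}, 168, 2008.

\bibitem{Carlier} G. Carlier. Fenchel--Young inequality with a remainder and applications to convex duality and optimal transport. \emph{SIAM J. Optim.}, 33, 2023.

\bibitem{BGSL} E. del Barrio, A. Gonz\'alez-Sanz and J.-M. Loubes. Central limit theorems for general transportation costs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 60, 2024.

\bibitem{survey} E. del Barrio, A. Gonz\'alez-Sanz, J.-M. Loubes and D. Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. arXiv:2505.19104, 2025.

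\bibitem{BGL} E. del Barrio, P. Gordaliza and J.-M. Loubes. A central limit theorem for $L_p$ transportation cost with applications to fairness assessment in machine learning. arXiv:1807.06796, 2018.

\bibitem{BL} E. del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.}, 47, 2019.

\bibitem{DM} A. Delalande and Q. M\'erigot. Quantitative stability of optimal transport maps under variations of the target measure. \emph{Duke Math. J.}, 172, 2023.

\bibitem{vdD} L. van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{EG} L. C. Evans and R. F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

\bibitem{GN} E. Gin\'e and R. Nickl. \emph{Mathematical Foundations of Infinite-Dimensional Statistical Models}. Cambridge University Press, 2016.

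\bibitem{Gromov} M. Gromov. Entropy, homology and semialgebraic geometry. \emph{Ast\'erisque}, 145--146, 1987.

\bibitem{HKMS} S. Hundrieser, M. Klatt, A. Munk and T. Staudt. A unifying approach to distributional limits for empirical optimal transport. \emph{Bernoulli}, 30, 2024.

\bibitem{HR} J.-C. H\"utter and P. Rigollet. Minimax estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 49, 2021.

\bibitem{JLS} W. Ji, L. Lei and A. Spector. Model-agnostic covariate-assisted inference on partially identified causal effects. arXiv:2310.08115, 2023.

\bibitem{KW} K. Kato and B. Wang. Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713, 2026.

\bibitem{Kono} H. Kono. Central limit theorems for optimal transport functionals. arXiv:2610.27857, 2026.

\bibitem{LNS} O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields}, 113, 1999.

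\bibitem{Liang} T. Liang. On the minimax optimality of estimating the Wasserstein metric. arXiv:1908.10324, 2019.

\bibitem{LvdL} A. R. Luedtke and M. J. van der Laan. Statistical inference for the mean outcome under a possibly non-unique optimal treatment strategy. \emph{Ann. Statist.}, 44, 2016.

\bibitem{MBNW} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 52, 2024.

\bibitem{MNW} T. Manole and J. Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.}, 34, 2024.

\bibitem{MT} O. Mischler and D. Trevisan. Quantitative stability in optimal transport for general power costs. arXiv:2407.19337, 2024.

\bibitem{NWB} J. Niles-Weed and Q. Berthet. Minimax estimation of smooth densities in Wasserstein distance. \emph{Ann. Statist.}, 50, 2022.

\bibitem{NWR} J. Niles-Weed and P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. \emph{Bernoulli}, 28, 2022.

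\bibitem{Villani} C. Villani. \emph{Topics in Optimal Transportation}. American Mathematical Society, 2003.

\bibitem{Yatracos} Y. G. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Ann. Statist.}, 13, 1985.

\bibitem{Yomdin} Y. Yomdin. Volume growth and entropy. \emph{Israel J. Math.}, 57, 1987.

\end{thebibliography}
\end{document}
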